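\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newt¬heorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Fully nonlinear Yamabe problem on conic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines when $\sigma_{n/2}$ curvature, or any curvature function of the same critical type, can be prescribed freely on a closed manifold with conic points. We begin with notation. Throughout, $(M^n,g_0)$ is closed and connected, and $n\ge3$. The Schouten tensor of a metric $g$ is
\[
A_g=\frac1{n-2}\Big(\Ric_g-\frac{R_g}{2(n-1)}g\Big),
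\]
and $\lambda(A_g)$ is the vector of its eigenvalues with respect to $g$. Let $\Gamma\subset\mathbb R^n$ be an open convex symmetric cone that contains the positive cone and lies in $\{\sigma_1>0\}$. Let $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ be symmetric, concave and homogeneous of degree one, with $f>0$ and $\partial_if>0$ in $\Gamma$, $f=0$ on $\partial\Gamma$, and $f(1,\dots,1)=1$. A metric is \emph{admissible} if $\lambda(A_g)\in\Gamma$. We look for admissible metrics $g=e^{2u}g_0$ with
\begin{equation}\label{main-eq}
f(\lambda(A_g))=K,
\end{equation}
where $K$ is a given positive function.

For $-1<\beta<0$, the Schouten eigenvalues of the cone $|x|^{2\beta}|dx|^2$ are a positive multiple of $(1,\dots,1,-1)$. The operators adapted to conic points are therefore those with
\begin{equation}\label{critical}
(1,\dots,1,-1)\in\partial\Gamma,
\end{equation}
and we assume \eqref{critical} from now on. The main example is a multiple of $\sigma_{n/2}^{2/n}$ on its G\aa rding cone, for even $n$. The quotients $\sigma_{n/2}/\sigma_l$ give further examples. In every dimension, odd or even, so does $(\det\Ric)^{1/n}$ on metrics of positive Ricci curvature.

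For $f=\sigma_1$ and constant $K$, equation \eqref{main-eq} is the Yamabe problem, completed by Aubin \cite{A} and Schoen \cite{S}. Its $\sigma_k$ version is due to Viaclovsky \cite{V}. Chang--Gursky--Yang \cite{CGY1,CGY2} solved the $\sigma_2$ problem in dimension four, and Gursky--Streets \cite{GS} proved uniqueness there. Gursky--Viaclovsky \cite{GV} treated $k>n/2$. Under \eqref{critical}, existence and compactness of smooth solutions on admissible classes other than the round one were obtained by Li--Nguyen \cite{LN1}. For $k<n/2$, singular solutions have been built by gluing; see \cite{SS,EG}.

We turn to conic metrics. A \emph{divisor} is a formal sum
\[
D=\sum_{i=1}^q\beta_ip_i,\qquad q\ge1,\quad -2<\beta_i<0,
\]
where the points of $P=\{p_1,\dots,p_q\}\subset M$ are distinct. A function $u\in C^\infty(M\setminus P)$, or the metric $e^{2u}g_0$, \emph{represents} $D$ if $u-\beta_i\log\dist(\cdot,p_i)$ is bounded near each $p_i$. We call $D$ \emph{conic} if all $\beta_i>-1$. A coefficient below $-1$ describes a complete end instead of a conic point. We call $D$ \emph{admissible} if some admissible metric represents it.

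Chang--Han--Yang \cite{CHY} classified the radial solutions of the $\sigma_k$ equation. For $k=n/2$ they include the footballs, which have two equal conic points. Li \cite{L} proved that solutions on $\mathbb R^n\setminus\{0\}$ that are singular at the origin are radial. Han--Li--Teixeira \cite{HLT} showed that on a flat background the isolated singularities of admissible metrics of constant $\sigma_{n/2}$ curvature are conic.

The model for a global theory is the 2-sphere. Troyanov \cite{Tr} proved that every positive smooth function is the curvature of a metric representing a conic divisor $D$, provided
\begin{equation}\label{troyanov}
\sum_i|\beta_i|<2\qquad\text{and}\qquad|\beta_j|<\sum_{i\ne j}|\beta_i|\quad\text{for all }j.
\end{equation}
Luo--Tian \cite{LT} showed that \eqref{troyanov} is necessary for constant positive curvature when $q\geq3$. Fang--Wei \cite{FW1} found a numerical obstruction to constant $\sigma_2$ curvature on conic 4-spheres, and studied the limit toward its equality case in \cite{FW2}. In \cite{FW1} they left open the existence of solutions, the case of general manifolds and the case of higher dimensions. They also proposed to look for a conformal counterpart of the Yau--Tian--Donaldson correspondence between canonical metrics and stability.

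We prove such a correspondence for the prescribed curvature problem. In this generality \eqref{main-eq} is not variational, and there is no Gauss--Bonnet--Chern formula from which a condition like \eqref{troyanov} could be read. We use instead the set of all admissible divisors, including those that are not conic. Our first result restricts this set. Here $Y$ denotes the Yamabe constant of a conformal class.

\begin{thm}\label{thm:bounds}
Suppose that $-\sum_{i=1}^lb_ix_i$ is an admissible divisor and $b_1>1$. Then:
\begin{enumerate}
\item[(a)] $b_1+b_i\le2$ for all $i\ge2$;
\item[(b)] $M$ is simply connected;
\item[(c)] $(b_1-1)^{n-1}\le\big(Y(M)/Y(S^n)\big)^{n/2}$;
\item[(d)] if $(M,g_0)$ is the round sphere, then $\sum_{i\ge2}b_i^{n-1}\le(2-b_1)^{n-1}$.
\end{enumerate}
\end{thm}

\begin{defn}\label{def:stable}
The \emph{threshold} of a divisor $D$ is
\[
\tau(D)=\sup\{s>0:\ sD\text{ is an admissible divisor}\},\qquad\sup\emptyset=0.
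\]
If $D$ is conic, its \emph{reflection} $D^j$ at $p_j$ is obtained by replacing $\beta_j$ with $-2-\beta_j$. Let $D$ be conic with $\tau(D)>1$.
\begin{itemize}
\item $D$ is \emph{stable} if $\max_j\tau(D^j)<1$.
\item $D$ is \emph{strictly semistable} if $\max_j\tau(D^j)=1$.
\item $D$ is \emph{unstable} if $\max_j\tau(D^j)>1$.
\end{itemize}
\end{defn}

We shall see that $\tau(D)>1$ exactly when $D$ is admissible. The threshold depends on $\Gamma$, $[g_0]$ and $D$, but not on $f$. For positive curvature on $S^2$ it would be $2/\sum|\beta_i|$, and stability would be precisely \eqref{troyanov}.

Fix a positive smooth function $d\le1$ on $M\setminus P$ that equals $\dist(\cdot,p_i)$ near each $p_i$. Let $\mathcal K$ be the set of positive $K\in C^\infty(M\setminus P)$ such that
\[
d^l|\nabla^l\log K|\text{ is bounded for each }l\ge1,\qquad d\,|\nabla\log K|\to0\text{ as }d\to0.
\]
These functions vary slowly at the conic points. Every positive smooth function on $M$ is one of them. We can now state the main theorem.

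\begin{thm}\label{thm:main}
Let $D$ be a conic divisor on $(M,g_0)$. Equation \eqref{main-eq} has an admissible solution representing $D$ for every $K\in\mathcal K$ if and only if $D$ is stable, that is,
\[
\max_j\tau(D^j)<1<\tau(D).
\]
If $D$ is stable, then for each $K\in\mathcal K$ the set of these solutions is compact in $C^\infty_{\rm loc}(M\setminus P)$. If $D$ is unstable, there is a positive $K\in C^\infty(M)$ for which no such solution exists.
\end{thm}

Theorem \ref{thm:bounds} turns this into explicit existence results. They apply in particular to constant $\sigma_{n/2}$ curvature and to constant $\det\Ric$. Put
\[
\widetilde\beta_j=-\Big(\sum_{i\ne j}|\beta_i|^{n-1}\Big)^{1/(n-1)}.
\]
For $n=4$ this is the quantity $\widetilde\beta_j$ of \cite{FW1}.

\begin{cor}\label{cor}
Let $D$ be conic. In each of the following cases, \eqref{main-eq} has an admissible solution representing $D$ for every $K\in\mathcal K$.
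\begin{enumerate}
\item $D$ is admissible and $M$ is not simply connected.
\item $D$ is admissible and $(1+\beta_j)^{n-1}>\big(Y(M)/Y(S^n)\big)^{n/2}$ for all $j$.
\item $[g_0]$ contains a smooth admissible metric, $(M,g_0)$ is not conformal to the round sphere, the points $p_i$ are arbitrary, and the $|\beta_i|$ are small enough.
\item $(M,g_0)$ is the round sphere, $\sum|\beta_i|<2$, and $\beta_j>\widetilde\beta_j$ for all $j$.
\end{enumerate}
\end{cor}

The footballs are the only conic solutions that we have found in the literature. Theorem \ref{thm:main} does have limits. It says nothing about uniqueness, and we do not compute $\tau$ in general. When $D$ is admissible but not stable, it does not decide whether one given $K$ is attained. Footballs, for instance, have constant curvature and strictly semistable divisors. In particular, we do not claim that the numerical condition of \cite{FW1} is sufficient.

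The proof rests on two observations. First, under \eqref{critical} the admissible conformal factors form a convex set that is closed under a regularized minimum. A bubble forming at $p_j$ can thus be cut out at its own scale and replaced by a complete end, which gives $\tau(D^j)\ge1$ without any analysis of the neck. Second, metrics representing divisors close to $D^j$ are barriers. They force a bubble at $p_j$ to decay at least as fast as a football, and this is impossible where $K$ decreases away from $p_j$.

Several ingredients come from elsewhere. The threshold is modelled on the Seshadri constants of complex geometry \cite{De}, and the gluing is the usual one of pluripotential theory. Volume comparison was used to exclude bubbles in \cite{GV,LN1}, and to exclude Green's functions in \cite{LN2}. Moving planes along the cylinder follow Chen--Li \cite{CL} and Li \cite{L}. The link between Ricci curvature and the $n$-Laplacian used in Theorem \ref{thm:bounds}(d) is that of Ma--Qing \cite{MQ}.

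Section 2 develops the calculus of admissible divisors and proves Theorem \ref{thm:bounds}. Section 3 studies blow-up limits and gives the a priori estimate. Section 4 contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor}.

\section{Admissible divisors}

With all derivatives and eigenvalues taken with respect to $g_0$, put
\[
A[u]=A_{g_0}-\nabla^2u+du\otimes du-\tfrac12|du|^2g_0,\qquad F[u]=f(\lambda(A[u])).
\]
Then $A[u]$ is the Schouten tensor of $e^{2u}g_0$, and \eqref{main-eq} reads $F[u]=Ke^{2u}$. We call $u$ admissible where $\lambda(A[u])\in\Gamma$. As a function of symmetric matrices, $f$ is monotone, concave and homogeneous, hence superadditive. We constantly use the \emph{touching principle}: if $u_1-u_2$ has a local maximum at $x$ and $u_2$ is admissible at $x$, then $u_1$ is admissible at $x$ and $F[u_1](x)\ge F[u_2](x)$.

\begin{lem}\label{lem:convex}
{\rm(i)} An admissible metric has positive Ricci curvature.

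{\rm(ii)} Let $u_0,u_1$ be admissible, and let $\chi$ be smooth and concave with $0\le\chi'\le1$. Then $u=u_0+\chi(u_1-u_0)$ is admissible, and
\[
F[u]\ge(1-\chi')F[u_0]+\chi'F[u_1].
\]
If $\chi'<1$, it suffices that $\lambda(A[u_1])\in\overline\Gamma$.
\end{lem}

\begin{proof}
(i) This is known; see \cite{GVW,LN1}. Let $\lambda\in\Gamma$, and let $\bar\lambda$ be the mean of $\lambda_1,\dots,\lambda_{n-1}$. By convexity and symmetry, $(\bar\lambda,\dots,\bar\lambda,\lambda_n)\in\Gamma$. If $\bar\lambda+\lambda_n\le0$, then $\bar\lambda>0$ and $(\bar\lambda,\dots,\bar\lambda,-\bar\lambda)\in\Gamma$, contrary to \eqref{critical}. So the Ricci eigenvalue $(n-1)(\bar\lambda+\lambda_n)$ is positive, and the others are treated alike.

(ii) With $\phi=u_1-u_0$, a direct computation gives
\[
A[u]=(1-\chi')A[u_0]+\chi'A[u_1]-\chi''\,d\phi\otimes d\phi+\chi'(1-\chi')\big(\tfrac12|d\phi|^2g_0-d\phi\otimes d\phi\big).
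\]
The last two terms have eigenvalues in $\overline\Gamma$, the last one by \eqref{critical}.
\end{proof}

\begin{lem}\label{lem:radial}
There are $r_0\in(0,\frac12)$ and $C_0$ such that the following holds for every $x\in M$ on $\{0<r\le r_0\}$, where $r=\dist(\cdot,x)$ and $t=\log r$.
\begin{enumerate}
\item[(i)] If $u=h(t)-t$ and $2C_0r^2<-h''\le1-h'^2$, then $u$ is admissible and $r^2F[u]\ge-\frac12h''-C_0r^2$.
\item[(ii)] For $|\alpha|\le2$, the function $\alpha\log r+r$ is nowhere admissible.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\nabla^2r=r^{-1}(g_0-dr^2)+O(r)$. So if $u=h(t)-t$ and $|h'|\le4$, then
\begin{equation}\label{radial}
r^2A[u]=\tfrac12(1-h'^2)(g_0-2dr^2)-h''dr^2+O(r^2).
\end{equation}
The main term equals $\frac12(1-h'^2+h'')(g_0-2dr^2)-\frac12h''g_0$, and (i) follows from \eqref{critical} and superadditivity. By \eqref{radial} we also have $r^2\Ric(\partial_r,\partial_r)=-(n-1)h''+O(r^2)$ for the metric $e^{2u}g_0$. In (ii), $h''=r$, so this is negative for small $r$.
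\end{proof}

Fix $\gamma\in(0,1)$. For $-2<\beta<0$ we use the \emph{model}
\[
\psi_\beta=\beta\log r-r^\gamma .
\]
By Lemma \ref{lem:radial}(i), it is admissible and satisfies $F[\psi_\beta]\ge\frac14\gamma^2r^{\gamma-2}$ in a punctured ball whose radius does not depend on the center.

\begin{lem}\label{lem:glue}
Let $u$ and $\psi$ be admissible near $\overline{B_{r_2}(x)}\setminus B_{r_1}(x)$. Suppose that $u$ extends admissibly outward, that $\psi$ extends admissibly inward, and that
\[
\max_{\partial B_{r_2}(x)}(u-\psi)+2<\min_{\partial B_{r_1}(x)}(u-\psi).
\]
Then there is an admissible function equal to $u$ outside $B_{r_2}(x)$ and to $\psi+c$ in $B_{r_1}(x)$, for some constant $c$. On the annulus it is at most $u$, and its $F$ is at least $\min(F[u],F[\psi])$.
\end{lem}

\begin{proof}
Choose $c$ so that $\psi+c-u<-1$ on the inner sphere and $\psi+c-u>1$ on the outer one. Let $\chi$ be smooth and concave, with $\chi(z)=z$ for $z\le-1$ and $\chi(z)=0$ for $z\ge1$. On the annulus take $u+\chi(\psi+c-u)$, and apply Lemma \ref{lem:convex}(ii).
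\end{proof}

\begin{lem}\label{lem:divisors}
Let $D=\sum\beta_ip_i$ be an admissible divisor, represented by the admissible function $u$.
\begin{enumerate}
\item[(i)] Some divisor $\sum\beta_i'p_i$ with $\beta_i'<\beta_i$ for all $i$ is admissible.
\item[(ii)] If $\beta_i\le\beta_i''<0$ for all $i$, then $\sum\beta_i''p_i$ is represented by an admissible function equal to $\psi_{\beta_i''}$ plus a constant near each $p_i$.
\item[(iii)] The admissible divisors supported on $P$ form a convex set.
\item[(iv)] By decreasing $u$ in an arbitrarily small ball about $p_i$, one can make it smooth and admissible across $p_i$.
\end{enumerate}
In particular, a divisor $D$ is admissible if and only if $\tau(D)>1$.
\end{lem}

\begin{proof}
(i) Take $\beta\in(-2,\beta_i)$, and a cutoff $\zeta$ with small support that equals $1$ near $p_i$. Consider $u+\eta\zeta(\psi_\beta-u)$ with $\eta>0$ small. Where $\zeta=1$ it is admissible by Lemma \ref{lem:convex}(ii). Elsewhere it is a small $C^2$ perturbation of $u$ on a compact subset of $M\setminus P$. Its coefficient at $p_i$ is $\beta_i+\eta(\beta-\beta_i)$.

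(ii) By (i) we may assume $\beta_i<\beta_i''$. Then $u-\psi_{\beta_i''}\to+\infty$ at $p_i$, and Lemma \ref{lem:glue} applies.

(iii) This is Lemma \ref{lem:convex}(ii) with $\chi$ linear.

(iv) For large $L$, the function $-Lr^2$ is admissible near $p_i$. Glue it to $u$, which tends to $+\infty$ at $p_i$, taking $r_1$ small.
\end{proof}

Part (ii) gives a representative in \emph{model form}. Such a representative satisfies $F[u]\ge c\,d^{\gamma-2}$ on $M\setminus P$ for some $c>0$.

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
Let $g=e^{2u}g_0$ be a representative in model form. Remove the singularities at $x_2,\dots,x_l$ by Lemma \ref{lem:divisors}(iv). This gives a smooth complete metric $\hat g\le g$ on $M\setminus\{x_1\}$ with $\Ric>0$. In the coordinate $s=e^cr^{1-b_1}/(b_1-1)$, for a suitable $c$, its end is
\[
(1+o(1))\big(ds^2+(b_1-1)^2s^2g_{S^{n-1}}\big).
\]
So its asymptotic volume ratio is $(b_1-1)^{n-1}$.

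(a) Suppose first that $b_i<1$. The ratio of the volume of the $g$-ball of radius $s$ about $x_i$ to the Euclidean volume tends to $(1-b_i)^{n-1}$ as $s\to0$. Fix a small $s$, and let the ball on which $g$ was modified shrink to $x_i$. The $\hat g$-ball of radius $s$ about $x_i$ then lies in the $g$-ball of radius $s+o(1)$, and $\hat g\le g$. The Bishop--Gromov inequality gives $b_1-1\le1-b_i$. If $b_i\ge1$, Lemma \ref{lem:divisors}(ii) lets us replace $b_i$ by any number in $(0,1)$. This gives $b_1\le1$, which is false.

(b) Otherwise the universal cover of $(M\setminus\{x_1\},\hat g)$ has at least two ends, because a punctured ball is simply connected when $n\ge3$. It then contains a line. By the Cheeger--Gromoll splitting theorem, this contradicts $\Ric>0$.

(c) On a complete manifold with $\Ric\ge0$ and asymptotic volume ratio $\vartheta>0$, compactly supported functions satisfy
\[
\frac{4(n-1)}{n-2}\int|\nabla\phi|^2\ge\vartheta^{2/n}\,Y(S^n)\,\|\phi\|_{2n/(n-2)}^2;
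\]
see \cite{B,BK}. A point has zero capacity, so $Y(M)$ is the infimum of the Yamabe quotient of $\hat g$ over $C_c^\infty(M\setminus\{x_1\})$. Since $R_{\hat g}>0$, (c) follows.

(d) Project stereographically from $x_1$, and write $g=e^{2U}|dy|^2$. Then
\[
\operatorname{div}\big(|\nabla U|^{n-2}\nabla U\big)=-|\nabla U|^{n-4}\Ric_g(\nabla U,\nabla U)\le0
\]
where $\nabla U\ne0$, and the left side vanishes where $\nabla U=0$. By the model form, the flux of $-|\nabla U|^{n-2}\nabla U$ out of small spheres about $x_i$ tends to $b_i^{n-1}|S^{n-1}|$. Its flux out of large spheres tends to $(2-b_1)^{n-1}|S^{n-1}|$. The divergence theorem gives (d).
\end{proof}

\section{Blow-up limits and related estimates}

We quote two results.

\smallskip\noindent\emph{Local estimates} (Chen \cite[Theorem 1(a)]{Ch}; see \cite{GW} for $\sigma_k$). Let $u$ be an admissible $C^4$ solution of $F[u]=\Phi(x,u)$ on a ball. On the concentric ball of half the radius, $|\nabla u|+|\nabla^2u|$ is bounded in terms of the geometry of the ball and the supremum of $\Phi$ and its derivatives of order at most two, evaluated at $(x,u(x))$. No lower bound for $\Phi$ is needed. If $\Phi(x,u(x))$ is also bounded below by a positive constant, the Evans--Krylov and Schauder theorems give the higher estimates.

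\smallskip\noindent\emph{Liouville theorem} (Li--Li \cite{LL}). If $U$ is an admissible solution of $F[U]=e^{2U}$ on Euclidean $\mathbb R^n$, then $e^{2U}|dy|^2$ is a round metric. In particular $U=-2\log|y|+O(1)$ at infinity.

\smallskip
Bubbles at a conic point live on the cylinder $\mathcal C=\mathbb R\times S^{n-1}$, with coordinates $(t,\xi)$ and the product metric as background. For a function $h(t)$ on $\mathcal C$, formula \eqref{radial} holds for $A[h]$ with $dt$ in place of $dr$, without the factor $r^2$ and without error. So $F[h]\ge-\frac12h''$ if $0<-h''\le1-h'^2$, and $h$ is not admissible where $h''\ge0$.

Let $w$ be admissible on $\mathcal C$, with $|\nabla w|$ bounded. By the touching principle, $w$ minus an affine function of $t$ has no local minimum. Hence $\underline w(t)=\min_\xi w(t,\xi)$ is concave. Also $w-\underline w$ is bounded. We may therefore define the \emph{slopes}
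\[
a_-=\lim_{t\to-\infty}\frac wt,\qquad a_+=-\lim_{t\to+\infty}\frac wt .
\]

\begin{lem}\label{lem:cyl}
Let $w$ be a smooth admissible solution of $F[w]=k(t)e^{2w}$ on $\mathcal C$, with $|\nabla w|$ bounded. Suppose that $k$ is positive and nonincreasing. Then $a_+\le a_-$, and equality holds if and only if $k$ is constant.
\end{lem}

\begin{proof}
We first show $a_->0$. Otherwise $\underline w$ is nonincreasing, so $F[w]\ge c>0$ for $t\le0$. Let $h=-\eta(t-t_0)^2$ with $\eta>0$. Since $|\nabla w|$ is bounded, $w-h$ attains a minimum, at a point where $|h'|\le\sup|\nabla w|$. For $t_0$ very negative this point has $t\le0$, and there $h$ is admissible with $F[h]\ge c$. As $\eta\to0$, the eigenvalues of $A[h]$ at that point subconverge to a nonnegative multiple of $(1,\dots,1,-1)$, where $f=0$. This is a contradiction.

Now assume $a_+\ge a_-$. We show that $k$ is constant and $a_+=a_-$. Fix $0<\alpha<\min(a_-,1)$, and let $B(t)=-\alpha t-e^{-\alpha t}$. There is $t_1$ such that, for $t\ge t_1$, $B$ is admissible and
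\[
B>w,\qquad F[B]\ge\tfrac12\alpha^2e^{-\alpha t}>ke^{2B}.
\]

\emph{Comparison on tails.} Let $T\ge t_1$. Let $W$ be admissible on $\{t\ge T\}$, with $F[W]\ge ke^{2W}$ and $W\ge-a_+t-C$, and suppose $W\ge w$ on $\{t=T\}$. We claim that $W\ge w$ on $\{t\ge T\}$. For $0<\eta\le1$ put $W_\eta=(1-\eta)W+\eta B$. By Lemma \ref{lem:convex}(ii) and the convexity of the exponential, $F[W_\eta]>ke^{2W_\eta}$. So $W_\eta$ cannot touch $w$ from above at an interior point. Moreover $W_\eta>w$ on $\{t=T\}$, and $W_\eta-w\to+\infty$ as $t\to\infty$, locally uniformly in $\eta$. Since $W_1>w$, it follows that $W_\eta>w$ for all $\eta\in(0,1]$. This proves the claim.

\emph{Moving planes.} Put $w_T(t,\xi)=w(2T-t,\xi)$. On $\{t\ge T\}$ we have $F[w_T]\ge ke^{2w_T}$, because $k$ is nonincreasing. By the concavity of $\underline w$, we also have $w_T\ge-a_-t-C_T\ge-a_+t-C_T'$ there. So $w_T\ge w$ on $\{t\ge T\}$ whenever $T\ge t_1$. Let $T_*$ be the infimum of the numbers $T'$ such that this inequality holds for all $T\ge T'$. If $T_*=-\infty$, then $w$ is nonincreasing in $t$, contrary to $a_->0$. Thus $T_*$ is finite.

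The segment from $w$ to $w_{T_*}$ consists of admissible functions. Hence $w_{T_*}-w\ge0$ is a supersolution of a linear, locally uniformly elliptic equation on $\{t\ge T_*\}$. Suppose it does not vanish identically. By the strong maximum principle and Hopf's lemma, it is positive for $t>T_*$, and $\partial_tw<0$ on $\{t=T_*\}$. For $T$ slightly less than $T_*$ we then have $w_T\ge w$ on $\{T\le t\le t_1+1\}$. Comparison on tails extends this to all $t\ge T$, contrary to the definition of $T_*$. So $w_{T_*}\equiv w$. Hence $a_+=a_-$, and $k$ is symmetric about $T_*$, so it is constant.

Finally, if $k$ is constant, apply the inequality to both $w(t,\xi)$ and $w(-t,\xi)$.
\end{proof}

From now on $D$ is an admissible conic divisor, and
\[
a_i=1+\beta_i\in(0,1),\qquad\gamma=\tfrac12\min_ia_i,\qquad\omega=d^{\gamma-2}.
\]
Shrink $r_0$ so that the balls $B_{2r_0}(p_i)$ are disjoint, $d=\dist(\cdot,p_i)$ on $B_{2r_0}(p_i)$, and $d\ge2r_0$ outside these balls. Fix an admissible representative $\bar u$ of $D$ in model form. For any representative $u$ of $D$ we write $v=u-\bar u$, which is a bounded function.

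\begin{lem}\label{lem:points}
There is $C$ such that every admissible representative $u$ of $D$ has the following properties.
\begin{enumerate}
\item[(i)] For $r\le r_0$, we have $v\ge\min_{\partial B_r(p_i)}v-C$ on $B_r(p_i)$.
\item[(ii)] There is $x_-$ with $d(x_-)\ge r_0$, $F[u](x_-)\le C$ and $v(x_-)\le\inf v+C$.
\item[(iii)] There is $x_+$ with $F[u](x_+)\ge\omega(x_+)/C$.
\item[(iv)] Let $\delta\le r_0$. If $d|\nabla u|\le\Lambda$ and $d^2F[u]\le\Lambda(d/\delta)^\gamma$ on $B_\delta(p_i)$, then $v\le\max_{\partial B_\delta(p_i)}v+C(\Lambda)$ on $B_\delta(p_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\underline u$ be smooth on $M\setminus P$ and equal to $\beta_i\log d+d$ on $B_{r_0}(p_i)$. For small $\eta>0$, the function $u-\underline u-\eta\log d$ tends to $+\infty$ at $p_i$. By Lemma \ref{lem:radial}(ii), it has no local minimum in $B_{r_0}(p_i)$. Letting $\eta\to0$, we find that on $B_r(p_i)$ the function $u-\underline u$ is at least its minimum over $\partial B_r(p_i)$. This gives (i). It also shows that $u-\underline u$ attains its infimum at a point $x_-$ with $d\ge r_0$, and touching gives (ii).

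For (iii), let $\psi$ be a representative in model form of the divisor in Lemma \ref{lem:divisors}(i). Then $u-\psi\to-\infty$ at $P$. Take $x_+$ to be a maximum point of $u-\psi$.

For (iv), let $h=(a_i-\eta)t-L(d/\delta)^\gamma$, where $t=\log d$, $0<\eta<a_i/2$ and $\frac12\gamma^2L>\Lambda+C_0$. For small $c=c(\Lambda)>0$, Lemma \ref{lem:radial}(i) gives $F[h-t]>F[u]$ on $B_{c\delta}(p_i)$. So $u-(h-t)$ has no local maximum there, and it tends to $-\infty$ at $p_i$. Letting $\eta\to0$ gives $v\le\max_{\partial B_{c\delta}(p_i)}v+C$ on $B_{c\delta}(p_i)$. The gradient bound covers the remaining annulus.
\end{proof}

For the continuity argument we need the more general equation
\begin{equation}\label{aux}
F[u]=Ke^{2u}+\theta\,\omega\,e^{-v},\qquad K\in\mathcal K,\quad\theta\ge0 .
\end{equation}
A \emph{solution} always means an admissible solution representing $D$. We call a subset of $\mathcal K$ \emph{controlled} if, for each $l\ge1$, $d^l|\nabla^l\log K|$ is bounded uniformly on it. For a solution put
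\[
\rho=d^2Ke^{2u}.
\]
Each $K\in\mathcal K$ satisfies
\begin{equation}\label{slow}
K(x)\le C\big(d(y)/d(x)\big)^\gamma K(y)\qquad\text{for }x,y\in B_{r_0}(p_i)\text{ with }d(x)\le d(y).
\end{equation}
Hence $\rho\,d^{-\gamma}\to0$ at $P$ for each single solution. By Lemma \ref{lem:points}(ii),
\begin{equation}\label{theta}
\theta e^{-v}\le C,
\end{equation}
with $C$ independent of $K$, $\theta$ and $u$. So the last term of \eqref{aux} is $O(d^\gamma)$ in the scale-invariant sense, and so are its derivatives as a function of $(x,u)$.

\begin{lem}\label{lem:rho}
If $K$ ranges over a controlled set, then all solutions of \eqref{aux} satisfy $\rho\le C$ and $d|\nabla u|\le C$, uniformly in $\theta\ge0$.
\end{lem}

\begin{proof}
Suppose that the maximum of $\rho_\nu$ is attained at $x_\nu$ and tends to infinity. Put $\mu_\nu=d(x_\nu)\rho_\nu(x_\nu)^{-1/2}$ and
\[
U_\nu(y)=u_\nu(\exp_{x_\nu}\mu_\nu y)-u_\nu(x_\nu).
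\]
Since $\mu_\nu/d(x_\nu)\to0$, on bounded sets of $y$ the ratios $d/d(x_\nu)$ and $K_\nu/K_\nu(x_\nu)$ tend smoothly to $1$, and $U_\nu\le o(1)$. By \eqref{theta} and the local estimates, a subsequence converges to an admissible solution of $F[U]=e^{2U}$ on $\mathbb R^n$. So $U=-2\log|y|+O(1)$ at infinity.

Choose $b\in(1,2)$ with $b+|\beta_1|>2$, and center $\psi_{-b}$ at $x_\nu$. Since $b<2$, the hypothesis of Lemma \ref{lem:glue} holds for $u_\nu$ and $\psi_{-b}$ with $r_1=\mu_\nu$ and $r_2=R\mu_\nu$, if $R$ and then $\nu$ are large. The ball $B_{r_2}(x_\nu)$ misses $P$. Hence $D-b\,x_\nu$ is admissible, contrary to Theorem \ref{thm:bounds}(a).

Thus $\rho\le C$. The gradient bound follows from the local estimates on balls about $x$ of radius comparable to $d(x)$, rescaled to unit size.
\end{proof}

Given $p_i$ and $\delta>0$, use the coordinates $x=\exp_{p_i}(\delta e^t\xi)$. Choose a point $y$ with $\dist(y,p_i)=\delta$, and define the \emph{rescalings}
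\[
w=u+\log d+\tfrac12\log K(y),\qquad k=K/K(y).
\]
Then $\rho=ke^{2w}$. As $\delta\to0$, the metric $d^{-2}g_0$ converges smoothly on compact sets to the product metric of $\mathcal C$.

\begin{lem}\label{lem:limit}
Let $u_\nu$ solve \eqref{aux}, with $K_\nu$ in a controlled set. Let $\delta_\nu\to0$, and suppose $\rho_\nu(x_\nu)\ge c>0$ at points with $c\le\dist(x_\nu,p_i)/\delta_\nu\le1/c$. Then a subsequence of the rescalings converges in $C^\infty_{\rm loc}(\mathcal C)$ to an admissible solution of $F[w]=ke^{2w}$ with bounded gradient. Moreover:
\begin{enumerate}
\item[(i)] $a_-\le a_i$;
\item[(ii)] for $0<b<\min(2,1+a_+)$, the divisor obtained from $D$ by replacing $\beta_i$ with $-b$ is admissible.
\end{enumerate}
\end{lem}

\begin{proof}
Convergence follows from Lemma \ref{lem:rho}, \eqref{theta} and the local estimates. Lemma \ref{lem:points}(i) gives $w\ge a_it-C$ for $t\le0$, which is (i). For (ii), center $\psi_{-b}$ at $p_i$. Up to additive constants, $u_\nu-\psi_{-b}$ converges locally to $w+(b-1)t$, and this tends to $-\infty$ as $t\to\infty$. So Lemma \ref{lem:glue} applies with $r_1=\delta_\nu$ and $r_2=R\delta_\nu$, for $R$ and then $\nu$ large.
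\end{proof}

Define the \emph{inner scale} $\delta_i(u)>0$ of a solution at $p_i$ by
\[
\sup_{B_{r_0}(p_i)}\rho\,d^{-\gamma}=\delta_i(u)^{-\gamma}.
\]

\begin{lem}\label{lem:inner}
Let $u_\nu$ solve \eqref{aux}, with $K_\nu$ in a controlled set. Suppose that \eqref{slow} holds at $p_i$ with a uniform constant, and that $\delta_\nu=\delta_i(u_\nu)\to0$. Then Lemma \ref{lem:limit} applies, and the limit has $a_-=a_i$.
\end{lem}

\begin{proof}
We drop the index $\nu$. On $B_{r_0}(p_i)$ we have $\rho\le(d/\delta)^\gamma$, with equality at some point $x$ of the closed ball. As $\rho\le C$, this point has $d(x)\le C\delta$. By \eqref{theta} and Lemma \ref{lem:rho}, we can apply Lemma \ref{lem:points}(iv) to get
\begin{equation}\label{upper}
v\le\max_{\partial B_\delta(p_i)}v+C\qquad\text{on }B_\delta(p_i).
\end{equation}
Together with \eqref{slow}, this gives $\rho\le C(d/\delta)^{2a_i-\gamma}$ on $B_\delta(p_i)$. Since $2a_i-\gamma>\gamma$, we obtain $d(x)\ge c\delta$, and hence $\rho(x)\ge c^\gamma$. So Lemma \ref{lem:limit} applies. In the limit, \eqref{upper} gives $w\le a_it+C$ for $t\le0$, and thus $a_-\ge a_i$.
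\end{proof}

We can now prove the a priori estimate.

\begin{thm}\label{thm:apriori}
Let $D$ be stable and $K\in\mathcal K$. There is $C$ such that every solution of \eqref{aux}, for every $\theta\ge0$, satisfies $\operatorname{osc}v\le C$. If $\theta=0$, then $|v|\le C$.
\end{thm}

\begin{proof}
Suppose $\delta_i(u_\nu)\to0$ for some $i$ and some sequence of solutions. The limit in Lemma \ref{lem:inner} has $k\equiv1$, since $d|\nabla\log K|\to0$. By Lemma \ref{lem:cyl}, $a_+=a_-=a_i$. The coefficient of $D^i$ at $p_i$ is $-(1+a_i)$. So Lemmas \ref{lem:limit}(ii) and \ref{lem:divisors}(ii) show that $sD^i$ is admissible for every $s\in(0,1)$. This contradicts stability.

Hence $\rho\le Cd^\gamma$ uniformly. Lemma \ref{lem:rho} bounds the oscillation of $v$ on the connected set $\{d\ge r_0\}$. Lemma \ref{lem:points}(i) and (iv), with $r=\delta=r_0$, extend this bound to $M\setminus P$. The bound on $\rho$ then gives $v\le C$. If $\theta=0$, Lemma \ref{lem:points}(iii) gives $Ke^{2\bar u}e^{2v}\ge\omega/C$ at $x_+$. Since $Ke^{2\bar u}\le C\omega$, we get $v(x_+)\ge-C$.
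\end{proof}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}: stable divisors]
Let $D$ be stable and $K\in\mathcal K$. Compactness follows from Theorem \ref{thm:apriori} and the local estimates. For existence we smooth the conic points and use degree theory on $M$.

\emph{Step 1: a smooth solution operator.} For small $\epsilon>0$, let $\omega_\epsilon$ be smooth and positive on $M$, with
\[
\omega_\epsilon=\epsilon^{-2}\text{ on }\{d\le\epsilon\},\qquad\omega_\epsilon=\omega\text{ on }\{d\ge2\epsilon\},\qquad\omega_\epsilon\le\epsilon^{-2}\text{ in between}.
\]
Fix $L$ with $|\beta_i|\log(L/2)>4$ for all $i$. On $B_{L\epsilon}(p_i)$, the function $-d^2/(2L\epsilon)^2$ has $A\ge(2L\epsilon)^{-2}g_0$ when $\epsilon$ is small. Glue it to $\bar u$ by Lemma \ref{lem:glue}, with $r_1=2\epsilon$ and $r_2=L\epsilon$. We obtain an admissible $\bar u_\epsilon\in C^\infty(M)$, equal to $\bar u$ on $\{d\ge L\epsilon\}$, with $F[\bar u_\epsilon]\ge\omega_\epsilon/C$.

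Next, extend the function $\underline u$ of Lemma \ref{lem:points} from $\{d\ge\epsilon\}$ to a smooth function $\underline u_\epsilon$ on $M$, with $|\nabla^l\underline u_\epsilon|\le C\epsilon^{-l}$ on $\{d\le\epsilon\}$ for $l=1,2$. Then $|\underline u_\epsilon-\bar u_\epsilon|\le C$. By Lemma \ref{lem:radial}(ii), $\underline u_\epsilon$ is nowhere admissible on $\{\epsilon\le d\le r_0\}$. So $F[\underline u_\epsilon]\le C\omega_\epsilon$ wherever it is admissible. These constants do not depend on $\epsilon$.

For positive $H\in C^3(M)$, consider the equation
\begin{equation}\label{proper}
F[\bar u_\epsilon+v]=\omega_\epsilon He^{-v}\quad\text{on }M .
\end{equation}
Touching at a maximum of $v$ and at a minimum of $\bar u_\epsilon+v-\underline u_\epsilon$ shows that admissible solutions satisfy
\begin{equation}\label{c0}
\log\min H-C\le v\le\log\max H+C,
\end{equation}
with $C$ independent of $\epsilon$. The local estimates then bound $v$ in $C^{4,\alpha}(M)$, for fixed $\epsilon$. The right side of \eqref{proper} is strictly decreasing in $v$. So the linearization is invertible, and admissible solutions are unique. Start the continuity method from $H=F[\bar u_\epsilon]/\omega_\epsilon$ and $v=0$. It shows that \eqref{proper} has a unique admissible solution for every $H$. The map $H\mapsto v$ is continuous and compact in $C^3(M)$.

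\emph{Step 2: the fixed point problem.} Put $G=Ke^{2\bar u}/\omega$. By \eqref{slow}, $G\le Cd^\gamma$. Let $G_\epsilon$ be $G$ times a cutoff that vanishes near $P$ and equals $1$ on $\{d\ge2\epsilon\}$. Fix $x_0\in M\setminus P$ and $s_0\in[\frac12,1)$. For $s\in[0,s_0]$ and $\varphi\in C^3(M)$, let $v$ solve \eqref{proper} with
\[
H=sG_\epsilon e^{3\varphi}+1-s,
\]
and set $\mathcal T_s\varphi=v-v(x_0)$. This is a compact homotopy, and $\mathcal T_0$ is a constant map.

Choose $C_1$ larger than the constant of Theorem \ref{thm:apriori}, and larger than the bound for $\operatorname{osc}v$ that \eqref{c0} gives when $\frac12\le H\le2$. Put
\[
N(\varphi)=\sup d^\gamma e^{3\varphi},\qquad R=e^{3C_1}+1 .
\]
A fixed point with $N(\varphi)\le R$ has $1-s_0\le H\le1+CRs$. By \eqref{c0}, $v$ is then bounded independently of $\epsilon$. It also solves an equation of the form $F[u]=\Phi(x,u)$, in which $v(x_0)$ is a bounded parameter. So these fixed points are bounded in $C^{4,\alpha}(M)$ for each $\epsilon$.

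Along any sequence $\epsilon\to0$, such fixed points subconverge in $C^\infty_{\rm loc}(M\setminus P)$, and $N$ converges because $\varphi$ is uniformly bounded. If $c$ is the limit of $v(x_0)$, the limit $u=\bar u+v$ represents $D$ and satisfies
\begin{equation}\label{limit-eq}
F[u]=se^{-3c}Ke^{2u}+(1-s)\,\omega\,e^{-v}.
\end{equation}
If $s>0$, adding a constant to $u$ turns \eqref{limit-eq} into \eqref{aux}. So $|\varphi|\le C_1$ in the limit, by Theorem \ref{thm:apriori}. If $s=0$, then $\frac12\le H\le2$ far along the sequence, and again $|\varphi|\le C_1$. In both cases the limit of $N$ is less than $R$.

Consequently, for small $\epsilon$ no $\mathcal T_s$ has a fixed point with $N(\varphi)=R$. The value of $\mathcal T_0$ lies in $\{N<R\}$. So the Leray--Schauder degree of $I-\mathcal T_s$ on the intersection of $\{N<R\}$ with a large ball of $C^3(M)$ is $1$. Hence $\mathcal T_{s_0}$ has a fixed point with $N<R$.

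\emph{Step 3: the limits.} Let $\epsilon\to0$. We obtain $\varphi$ with $|\varphi|\le C_1$, and a constant $c$, such that $\bar u+\varphi$ is admissible and
\[
F[\bar u+\varphi]=e^{-c}\big(s_0Ke^{2(\bar u+\varphi)}+(1-s_0)\,\omega\,e^{-\varphi}\big).
\]
The expression in parentheses is at most $C\omega$ everywhere, and at least $1/C$ on $\{d\ge r_0\}$, uniformly in $s_0$. So Lemma \ref{lem:points}(ii) and (iii) bound $|c|$ uniformly in $s_0$. Let $s_0\to1$, using the local estimates. In the limit, $u=\bar u+\varphi-c/2$ is admissible, represents $D$, and satisfies $F[u]=Ke^{2u}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: divisors that are not stable]
If $\tau(D)\le1$, no admissible metric represents $D$. So assume $\tau(D)>1$ and $\tau(D^j)\ge1$. Write $p=p_j$ and $a=a_j$. Theorem \ref{thm:bounds}(a), applied to $sD^j$ as $s\uparrow1$, gives
\begin{equation}\label{amin}
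a\le a_i\qquad\text{for all }i.
\end{equation}

We shall take $K$ to decrease away from $p$ and to increase away from the other points. Fix a mollifier supported in $[-1,0]$. A \emph{rate} $\kappa$ is the mollification of a nondecreasing function $\kappa^0:\mathbb R\to[0,3]$ that tends to $0$ at $-\infty$. Note that $\kappa^0\le\kappa\le3$. Fix a cutoff $\zeta(t)$ equal to $1$ for $e^t\le r_0$ and to $0$ for $e^t\ge\frac32r_0$. Given rates $\kappa_1,\dots,\kappa_q$, let $K=1$ outside the balls $B_{2r_0}(p_i)$. Inside them, let $K$ be the function of $t=\log d$ with
\[
\partial_t\log K=\zeta\kappa_i\ \text{ near }p_i\ \ (i\ne j),\qquad\partial_t\log K=-\zeta\kappa_j\ \text{ near }p .
\]
These functions form a controlled subset of $\mathcal K$. At $p_i$, $i\ne j$, they satisfy \eqref{slow} with $C=1$. Below, solutions are those of \eqref{aux} with $\theta=0$ and $K$ of this form.

\emph{Step 1: the other points.} Let $i\ne j$. Let $m_i(r)$ be the supremum of $\kappa_i(\log\delta_i(u))$ over all choices of rates and all solutions with $\delta_i(u)\le r$. We claim that $m_i(r)\to0$ as $r\to0$.

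Otherwise Lemma \ref{lem:inner} gives a limit with $a_-=a_i$, in which $k(t)$ is nondecreasing and not constant. Lemma \ref{lem:cyl}, applied to $w(-t,\xi)$, gives $a_+>a_i$. By Lemma \ref{lem:limit}(ii), there is an admissible divisor with coefficient $-b<-(1+a_i)$ at $p_i$ and coefficient $-(1-a)$ at $p$. Theorem \ref{thm:bounds}(a) yields $a_i<a$, contrary to \eqref{amin}.

Now fix $\kappa_i^0(t)=\min\{3,\,m_i(e^t)+e^t\}$ for all $i\ne j$. Then $\kappa_i(\log r)>m_i(r)$ for all small $r$. So no solution has a small inner scale at $p_i$. That is, for every choice of $\kappa_j$ and every solution,
\begin{equation}\label{others}
\delta_i(u)\ge c>0\qquad(i\ne j).
\end{equation}

\emph{Step 2: a barrier.} Define the \emph{outer scale} $\delta=\delta^*(u)$ by
\[
\sup_{B_{r_0}(p)}\rho\,d^{\gamma}=\delta^\gamma .
\]
By Lemma \ref{lem:rho}, $\rho\le C\delta^\gamma$ on $\{d\ge r_0\}$. By \eqref{others}, Lemma \ref{lem:points}(iv) applies on $B_{r_0}(p_i)$ for $i\neq j$, and $K\le1$ there. Hence
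\begin{equation}\label{decay}
\rho\le(\delta/d)^\gamma\ \text{ on }B_{r_0}(p),\qquad\rho\le C(\delta d)^\gamma\ \text{ on }M\setminus B_{r_0}(p).
\end{equation}

Let $a/2\le a'<a$, and let $D'$ be the divisor of Lemma \ref{lem:divisors}(i). Choose $\eta>0$ small, and then $s<1$ close to $1$. The divisor $(1-\eta)sD^j+\eta D'$ is admissible. Its coefficient at $p$ is below $-1-a'$, and its coefficient at each other $p_i$ is below $\beta_i$. By Lemma \ref{lem:divisors}(ii), there is therefore an admissible $\psi$ in model form with coefficient $-1-a'$ at $p$, and with coefficients less than $\beta_i$ at the other points. Put
\[
\Psi=\psi-4\gamma^{-2}\zeta_1\,(\delta/d)^\gamma,
\]
where $\zeta_1$ is a cutoff supported in $B_{2r_1}(p)$ and equal to $1$ on $B_{r_1}(p)$.

If $r_1$ is small and $R$ is large, depending on $a'$ and $\psi$, then Lemma \ref{lem:radial}(i) shows that on $B_{r_1}(p)\setminus B_{R\delta}(p)$ the function $\Psi$ is admissible and
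\[
d^2F[\Psi]\ge\tfrac12\gamma^2d^\gamma+2(\delta/d)^\gamma-C_0d^2>(\delta/d)^\gamma .
\]
Outside $B_{r_1}(p)$, it differs from $\psi$ by $O(\delta^\gamma)$ in $C^2$, on a compact subset of $M\setminus P$. So for small $\delta$ it is admissible there, with $d^2F[\Psi]\ge d^\gamma/C$. By \eqref{decay}, $F[\Psi]>F[u]$ on all of $M\setminus(P\cup B_{R\delta}(p))$ once $\delta$ is small.

Since $u-\Psi\to-\infty$ at the points $p_i$, $i\neq j$, its maximum over this set is attained on $\partial B_{R\delta}(p)$. Together with Lemma \ref{lem:rho}, this gives, for small $\delta$,
\begin{equation}\label{outer}
u\le\max_{\partial B_\delta(p)}u-(1+a')\log(d/\delta)+C(a')\qquad\text{on }B_{r_0}(p)\setminus B_\delta(p).
\end{equation}

\emph{Step 3: the bubble at $p$.} Consider solutions with $\delta_\nu=\delta^*(u_\nu)\to0$. Since $K$ is nonincreasing in $d$ near $p$, \eqref{outer} gives $\rho\le C(\delta/d)^{2a'}$ on $B_{r_0}(p)\setminus B_\delta(p)$. Here $2a'>\gamma$. So a point where $\rho=(\delta/d)^\gamma$ has $d\le C\delta$. It also has $d\ge c\delta$, because $\rho\le C$. Thus Lemma \ref{lem:limit} applies, and the limit has $a_-\le a$. By \eqref{outer}, $a_+\ge a'$ for every $a'<a$. Hence $a_+\ge a_-$, and Lemma \ref{lem:cyl} shows that $k$ is constant.

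Let $m(r)$ be the supremum of $\kappa_j(\log\delta^*(u))$ over all choices of $\kappa_j$ and all solutions with $\delta^*(u)\le r$. We have just proved that $m(r)\to0$ as $r\to0$.

\emph{Step 4: the choice of $K$.} For $0<\epsilon<r_0$ put
\[
\kappa_j^0(t)=\min\{3,\,m(e^t)+e^t\}\ \text{ if }e^t<\epsilon,\qquad\kappa_j^0(t)=3\ \text{ if }e^t\ge\epsilon .
\]
As in Step 1, every solution has $\delta^*(u)\ge c>0$, with $c$ independent of $\epsilon$.

On the other hand, $K$ is a multiple of $d^{-3}$ on $B_{r_0}(p)\setminus B_\epsilon(p)$. By Lemmas \ref{lem:points}(i) and \ref{lem:rho}, $u\le\min_{\partial B_\epsilon(p)}u+C$ on this annulus. Since $\rho\le C$ on $\overline{B_\epsilon(p)}$, we get $\rho\le C\epsilon/d$ on the annulus. Therefore $\delta^*(u)\le C\epsilon$. For small $\epsilon$ this is a contradiction, so there is no solution for this $K\in\mathcal K$.

\emph{Step 5: the unstable case.} Suppose $\tau(D^j)>1$. Then Theorem \ref{thm:bounds}(a) gives $a<a_i$ for $i\ne j$, and we may take $\kappa_i=0$. Indeed, a limit in Step 1 now has $a_+=a_i$. Lemma \ref{lem:limit}(ii) and Theorem \ref{thm:bounds}(a) would give $a_i\le a$. So \eqref{others} still holds.

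In Step 2 we may take $a'>a$, using $sD^j$ with some $s>1$. A limit in Step 3 would then have $a_+>a_-$, which Lemma \ref{lem:cyl} forbids. So $\delta^*(u)\ge c$ for every choice of $\kappa_j$. In Step 4 take $\kappa_j^0=0$ for $e^t<\epsilon$. The resulting $K$ is constant near each point of $P$, so it is smooth and positive on $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm:main}, it suffices to prove stability. If $\tau(D^j)\ge1$, apply Theorem \ref{thm:bounds} to $sD^j$ and let $s\uparrow1$. We find that $M$ is simply connected and that
\[
(1+\beta_j)^{n-1}\le\big(Y(M)/Y(S^n)\big)^{n/2}.
\]
On the round sphere we also find $|\widetilde\beta_j|\le|\beta_j|$. This proves (1) and (2). It proves (4) once $D$ is known to be admissible.

For that, let $u_i=-\log(1-\cos\dist(\cdot,p_i))$ on the unit sphere. The metric $e^{2u_i}g_0$ is flat. If $\sum|\beta_i|<2$, then $\frac12\sum|\beta_i|u_i$ is a convex combination of the $u_i$ and the admissible function $0$, with positive weight on $0$. It represents $D$, and it is admissible by Lemma \ref{lem:convex}(ii).

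For (3), the proof of Lemma \ref{lem:divisors}(i) applies to a smooth admissible function and produces an admissible divisor supported on $P$. By Lemma \ref{lem:divisors}(ii), $D$ is admissible when the $|\beta_i|$ are small. Since $Y(M)<Y(S^n)$ by \cite{A,S}, the condition in (2) also holds when they are small.
\end{proof}

\begin{rem}
For one conic point, put $\tau_p=\tau(-p)\in[0,2]$. Since $\tau(sD)=\tau(D)/s$, the divisor $\beta p$ is stable exactly when
\[
1+\beta>|1-\tau_p| .
\]
On the round sphere $\tau_p=2$, so no such divisor is stable. Now perturb the round metric slightly, away from $p$, to a metric that is not conformally flat. Then $\tau_p$ is close to $2$, and it is less than $2$ by Theorem \ref{thm:bounds}(c). So all three cases of Definition \ref{def:stable} occur in one conformal class that is not locally conformally flat, in every dimension $n\ge3$.
\end{rem}

\end{document}
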